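\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,paralist}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prp}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{mthm}{Main Theorem}
\newtheorem{mcor}[mthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\HA}{\mathscr{A}}
\newcommand{\HB}{\mathscr{B}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\comp}{\mathrm{c}}

\begin{document}
\title{Sheets and asphericity of line arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the full monomial line arrangement remains $K(\pi,1)$ when a sparse set of lines is deleted from all three of its pencils. Sparse sets can have positive density. As a consequence, we determine the threshold for asphericity of a random subarrangement: it lies at $N^{1/3}$ deleted lines out of $3N$. For the proof, we cut spherical diagrams along their folds into flat sheets, and apply the Gauss--Bonnet formula to the sheets rather than to the chambers. The negative curvature that this requires comes from an obstruction in additive combinatorics.
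\end{abstract}

\section{Introduction}

A \emph{line arrangement} is a finite collection $\HA$ of lines in $\CC P^2$. It is \emph{aspherical}, or $K(\pi,1)$, if its complement $\HA^{\comp}$ has a contractible universal cover. This is equivalent to asphericity of the corresponding arrangement of planes in $\CC^3$.

By Dimca--Papadima~\cite{DP} and Randell~\cite{Ran}, the space $\HA^{\comp}$ is \emph{minimal}: it is homotopy equivalent to a $2$-complex whose numbers of cells are its Betti numbers. Adiprasito~\cite{Adi} proved minimality by a combinatorial method that applies to all $2$-arrangements. So the cells of the best model can be counted. Much less is known about how they are attached, and the oldest question of this kind asks when the model is a classifying space.

The list of positive answers is short; see~\cite{FR2} and the introduction of~\cite{Mue}. It consists essentially of simplicial arrangements~\cite{Del}, supersolvable arrangements~\cite{Ter}, reflection arrangements~\cite{Bes} with some of their restrictions, and real arrangements whose Falk complex is non-positively curved~\cite{Falk,Paris,GH}. Each case rests on an exact global structure. Generic arrangements, at the other extreme, are not aspherical~\cite{Hat}.

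\begin{problem}[Stability]\label{prb:stab}
Can asphericity survive a random perturbation that destroys the structure responsible for it?
\end{problem}

A natural test case is the \emph{full monomial arrangement}. Put $\zeta=e^{2\pi i/N}$. The arrangement consists of the three coordinate lines $uvw=0$ and the three pencils
\[u=\zeta^a v,\qquad v=\zeta^b w,\qquad w=\zeta^c u\qquad (a,b,c\in\Z/N).\]
Three lines, one from each pencil, are concurrent precisely if $a+b+c=0$. For a triple $H=(H_1,H_2,H_3)$ of subsets of $\Z/N$, let $\HA(H)$ be obtained by deleting the lines with $a\in H_1$, $b\in H_2$ and $c\in H_3$. The freeness of these arrangements was studied by Marchesi and Vall\`es~\cite{MV}. If one $H_i$ is empty, then $\HA(H)$ is supersolvable, and hence aspherical.

\begin{problem}[Deletion from three pencils]\label{prb:del}
When is $\HA(H)$ aspherical if $H_1$, $H_2$ and $H_3$ are all nonempty?
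\end{problem}

The usual tools fail here for three reasons.
\begin{compactitem}[$\circ$]
\item Projection from the center of a pencil is no longer a fibration.
\item The complement is covered by that of a periodic real arrangement, to which one can try to apply Falk's weight test~\cite{Falk}. But the test needs a right angle at every double point. There are now three kinds of double points, and they ask for right angles at all three corners of the triangles of a flat tiling.
\item The intersection lattice does not contain the answer; see Corollary~\ref{mcor:gal}.
\end{compactitem}

\medskip
Fix the constant $K=10^{20}$. Write $\|r\|$ for the distance of $r\in\Z/N$ from $0$. Call $H$ \emph{sparse} if $N\ge K$, if $\|h-h'\|\ge K$ for distinct elements $h,h'$ of the same $H_i$, and if
\[\|h_1+h_2+h_3\|\ge K\qquad\text{for all } h_1\in H_1,\ h_2\in H_2,\ h_3\in H_3.\]

\begin{mthm}[Theorem~\ref{thm:plane}]\label{mthm:main}
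If $H$ is sparse, then $\HA(H)$ is aspherical.
\end{mthm}

The minimal model of $\HA(H)^{\comp}$ is then a classifying space. In particular, the fundamental group is torsion-free, and its cohomology is that of the complement. If $2K$ divides $N$, one may take for $H_1,H_2$ arbitrary sets of multiples of $2K$, and for $H_3$ an arbitrary set of odd multiples of $K$. Thus a positive proportion of the lines can be deleted from every pencil, in exponentially many ways.

The theorem answers Problem~\ref{prb:stab}, and it is strong enough to locate the threshold.

\begin{mthm}\label{mthm:random}
Delete each of the $3N$ lines of the pencils independently with probability $p=p(N)\le\frac12$. As $N\to\infty$, the probability that the remaining arrangement is aspherical tends to
\[1\quad\text{if } pN^{2/3}\to0,\qquad\qquad 0\quad\text{if } pN^{2/3}\to\infty.\]
\end{mthm}

The fibrations are lost much earlier, at $p\approx 1/N$. Moreover, sparsity is not invariant under the Galois group, which acts by $H\mapsto tH$ for $t\in(\Z/N)^\times$ and preserves the intersection lattice.

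\begin{mcor}\label{mcor:gal}
Let $N$ be prime, let $1\le|H_i|\le k$ for all $i$, and suppose that $0\notin H_1+H_2+H_3$. Then all but at most $8Kk^3$ of the $N-1$ Galois conjugates $\HA(tH)$ are aspherical. If $\HA(H)$ has three lines, one from each pencil, that meet pairwise in double points, then at least one conjugate is not aspherical.
\end{mcor}

Both conclusions apply to $H=(\{0\},\{0\},\{-2\})$ for large primes $N$. So no criterion that reads only the intersection lattice can yield Main Theorem~\ref{mthm:main}.

We do not solve Problem~\ref{prb:del} completely. Some condition on $h_1+h_2+h_3$ is necessary (Lemma~\ref{lem:simple}), but we leave most of its small values undecided. The size of $K$ is an artifact of the proof. The main ingredients are:
\begin{compactitem}[$\circ$]
\item the $2$-complex that Falk~\cite{Falk} associates to a real line arrangement, a relative of the complex of Charney and Davis~\cite{CD}; see Section~\ref{ssc:falk};
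\item the shortest relations in the braid group on three strands, known from Appel--Schupp~\cite{AS} and Crisp~\cite{Crisp}; see Lemma~\ref{lem:link};
\item Gersten's method of weights on spherical diagrams~\cite{Ger}, which we apply to whole \emph{sheets}, with weights that depend on the diagram; see Section~\ref{sec:sheets};
\item signs on the lines of a sheet. They obey the local consistency condition that Yoshinaga~\cite{Yos} uses to construct spheres. We use it to exclude them; see Lemma~\ref{lem:height}.
\end{compactitem}

\section{Preliminaries}

\subsection{The triangular lattice with holes}\label{ssc:plane}

Let $E=\{(x,y,z)\in\R^3: x+y+z=0\}$. We usually denote its points by $(x,y)$. The \emph{lattice lines} $x=a$, $y=b$, $z=c$, with $a,b,c\in\Z$, form three \emph{families} and tile $E$ by equilateral \emph{unit triangles}. The distance of two points is the largest difference of their coordinates, so the distance of $(x,y,z)$ from the line $x=a$ is $|x-a|$. \emph{All angles are measured in units of $\pi/3$.}

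Let $H_1,H_2,H_3\subset\Z$. The lines $x=h_1$, $y=h_2$, $z=h_3$ with $h_i\in H_i$ are the \emph{holes}. The other lattice lines form an arrangement $\HB$, and $M\subset E\otimes\CC$ denotes the complement of its complexification. Sparsity is defined as before, with $|\cdot|$ in place of $\|\cdot\|$.

\begin{theorem}\label{thm:plane}
If $H_1,H_2,H_3\subset \Z$ are sparse, then $M$ is aspherical.
\end{theorem}

This implies Main Theorem~\ref{mthm:main}. Indeed, take the preimages in $\Z$ of the given subsets of $\Z/N$. Then
\[(u/v,\;v/w,\;w/u)=(e^{2\pi ix/N},\,e^{2\pi iy/N},\,e^{2\pi iz/N})\]
defines a covering map $M\to\HA(H)^{\comp}$.

Until the end of Section~\ref{sec:proof}, the holes are assumed to be sparse. We use this in the following form.
\begin{compactitem}
\item[(S)] \emph{At most two holes pass within distance $K/4$ of any point, and they belong to different families.}
\end{compactitem}
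In particular, all chambers of $\HB$ are bounded. A vertex of $\HB$ is either a triple point, with six sectors of angle $1$, or a double point, with two acute sectors of angle $1$ and two obtuse sectors of angle $2$. A double point lies on a hole of the third family. A \emph{symmetry} is a composition of lattice translations, permutations of the coordinates and the map $-\mathrm{id}$. Symmetries preserve sparsity.

\subsection{The Falk complex}\label{ssc:falk}

For a face $F$ of $\HB$, let $U_F$ be its open star, and let $M_F=\{\xi\in M:\operatorname{Re}\xi\in U_F\}$. Consider all components of the preimages of all $M_F$ in the universal cover $\widetilde M$, ordered by reverse inclusion. If $F$ is a chamber, then $M_F$ is contractible, and each component over it lies in exactly one component over each face of its closure. So this poset is the face poset of a polygonal $2$-complex $D$. There is a map $D\to E$ that sends every cell isomorphically to a face of $\HB$.

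\begin{lemma}[cf.\ \cite{Falk}, {\cite[Thm.\ 3.4]{GH}}]\label{lem:falk}
The complex $D$ is homotopy equivalent to $\widetilde M$.
\end{lemma}

\begin{proof}
The set $U_F$ is convex and meets only the lines that contain $F$. Hence the inclusion of $M_F$ into the complement of these lines is a homotopy equivalence. That complement is aspherical, and the inclusion factors through $M$. So $M_F$ is aspherical and $\pi_1$-injective in $M$, and all our components are contractible. Every point of $\widetilde M$ lies in a smallest one. By McCord's theorem~\cite[Thms.\ 2 and 6]{McC}, $\widetilde M$ is homotopy equivalent to the order complex of the poset.
\end{proof}

\subsection{Folds and signs}\label{ssc:signs}

Let $e$ be an edge of $D$ over the line $\lambda=0$, where $\lambda$ is one of $x-a$, $y-b$, $z-c$. Choose a branch of $\arg\lambda$ on the corresponding subset of $\widetilde M$. The $2$-cells containing $e$ correspond to the intervals $|\arg\lambda-n\pi|<\pi/2$, $n\in\Z$. The \emph{exponent} of a \emph{passage} through $e$ from one $2$-cell to another is the increment of $n$. It is a nonzero integer, and it changes sign if the passage is reversed.

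A passage of even exponent is a \emph{fold}; its two cells lie over the same chamber. A passage of odd exponent is a \emph{crossing}. The \emph{sign} of a crossing is the sign of its exponent when it is traversed in the direction of increasing $\operatorname{Re}\lambda$. A symmetry changes all signs or none.

A \emph{circuit} is a closed path without backtracking in the link of a vertex of $D$. It runs through a cyclic sequence of sectors at the image $v$ of the vertex, separated by passages, and it reverses direction precisely at the folds. Its \emph{angle} is the sum of the angles of these sectors. A circuit is
\begin{compactitem}[$\circ$]
\item \emph{flat} if it has no folds and goes around $v$ once;
\item \emph{straight} if it consists of two halves of angle $3$, separated by two folds;
\item a \emph{pinch} if $v$ is a double point and the circuit stays in one acute sector.
\end{compactitem}
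The following lemma is proved in the appendix.

\begin{lemma}\label{lem:link}
Consider a circuit at a vertex over $v$.
\begin{compactenum}[\rm (1)]
\item No line through $v$ carries exactly one passage; in particular, a pinch has at least four passages. If $v$ is a triple point, the circuit does not stay in one sector.
\item The circuit is flat, or straight, or a pinch, or its angle is at least $8$.
\item If it is flat, the two crossings on each line have the same sign. If moreover $v$ is a triple point, the signs of the three lines are not all equal.
\item If it is straight and $v$ is a triple point, the two crossings in each half have opposite signs.
\end{compactenum}
\end{lemma}

\section{The curvature of sheets}\label{sec:sheets}

Suppose that $M$ is not aspherical. By Lemma~\ref{lem:falk}, the simply connected $2$-complex $D$ is not contractible. So it admits a \emph{reduced spherical diagram}~\cite{Ger}. This is a cell decomposition $\Sigma$ of the $2$-sphere with a map $\Sigma\to D$ that is an isomorphism on every cell, and such that the two faces at any edge have different images. We fix such a diagram, and give its faces the metric of the corresponding chambers.

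Every edge of $\Sigma$ is a fold or a crossing, and every vertex determines a circuit. We call a vertex flat, straight or a pinch according to its circuit.

\subsection{The Gauss--Bonnet formula}

Cut $\Sigma$ along all folds. The resulting compact surfaces are the \emph{sheets}. The map from a sheet to $E$ is a local isometry, except at interior vertices of angle $12,18,\dots$. We call every boundary vertex of a sheet a \emph{corner}, even if its angle is $3$. The corners at a vertex of $\Sigma$ are the parts into which the folds divide its circuit. Write $\ell(\cdot)$ for the angle of a corner or an interior vertex. The classical Gauss--Bonnet formula for a sheet $S$ reads
\begin{equation}\label{eq:gb}
\sum_{\kappa\text{ corner}}\big(3-\ell(\kappa)\big)-\sum_{v\text{ interior}}\big(\ell(v)-6\big)=6\chi(S).
\end{equation}
In particular, no sheet is a sphere, so $\chi(S)\le1$, with equality only for discs.

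Suppose that every corner $\kappa$ is given a \emph{credit} $c(\kappa)\ge0$. Define its \emph{weight}, and the credit of a sheet, by
\[w(\kappa)=\ell(\kappa)+1-c(\kappa),\qquad c(S)=\sum_{\kappa\text{ corner}}c(\kappa)+\sum_{v\text{ interior}}\big(\ell(v)-6\big).\]
For a vertex $v$ that lies on a fold, let $w(v)$ be the total weight of the corners at $v$.

\begin{lemma}\label{lem:gb}
$\displaystyle\sum_{v}\big(8-w(v)\big)+\sum_S\big(2\chi(S)-c(S)\big)=16$, where $v$ ranges over the vertices on folds.
\end{lemma}

\begin{proof}
Let the graph of folds have $f_0$ vertices and $f_1$ edges. There are $2f_1$ corners, and $f_0-f_1+\sum_S\chi(S)=2$. Multiplying by $8$ gives
\[16=\sum_v\big(8-w(v)\big)+\sum_S\Big(8\chi(S)-\sum_{\kappa\text{ in }S}\big(4-w(\kappa)\big)\Big).\]
Substitute $4-w(\kappa)=3-\ell(\kappa)+c(\kappa)$ and use~\eqref{eq:gb}.
\end{proof}

\subsection{Distributing the credit}

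We aim for $w(v)\ge8$ at every vertex and $c(S)\ge2$ for every disc. Corners at straight vertices and pinches can afford no credit, while all others can afford one unit. This fails to suffice near the intersection of two holes, where a unit triangle has two double points as vertices. We therefore make an adjustment there.

\begin{definition}[Tips]
Let two holes meet. After a symmetry, they are $x=0$ and $y=0$. The points $(1,1)$ and $(-1,-1)$ are the \emph{tips} of this intersection. The chamber with vertices $(1,1)$, $(1,0)$, $(0,1)$ is the \emph{tip triangle} of $(1,1)$. Its sector at $(1,1)$ is the \emph{tip sector}, and the two sectors adjacent to this one are the \emph{side sectors}. The same terms apply to $(-1,-1)$.
\end{definition}

By (S), a tip is a triple point and belongs to only one intersection of holes. The other two vertices of its triangle are double points.

\begin{definition}[Credits]\label{def:credit}
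A sheet is \emph{small} if it is a single face over a tip triangle, and its two corners over double points are at pinches. Its corner over the tip is a \emph{small corner}. A \emph{pleat} is a corner of angle $7$ whose two neighbors in its circuit, which may coincide, are small corners.

Small corners get credit $2$. The following corners get credit $0$:
\begin{compactitem}[$\circ$]
\item all corners at straight vertices and at pinches;
\item over a tip, the corners of angle $1$ in a side sector, the corners of angle $3$ that cover the tip sector, and the pleats.
\end{compactitem}
All other corners get credit $1$.
\end{definition}

\begin{lemma}\label{lem:vertex}
Every vertex $v$ on a fold satisfies $w(v)\ge8$.
\end{lemma}

\begin{proof}
A straight vertex has two corners of weight $4$, and a pinch has at least four corners of weight $2$. Every corner that is not small has $w\ge\ell$. By Lemma~\ref{lem:link}(2), it remains to treat a vertex over a tip that has a corner of angle $1$ in the tip sector. Call such corners \emph{narrow}. Their weight is $0$ if they are small, and $1$ otherwise.

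By Lemma~\ref{lem:link}(1), not all corners at $v$ are narrow. Let $\kappa_1,\dots,\kappa_r$ be a maximal run of consecutive corners that are not narrow. Each corner begins in the sector in which its predecessor ends, and runs in the opposite direction. So $\kappa_1$ begins and $\kappa_r$ ends in the tip sector, and both have angle at least $2$. We observe:
\begin{compactitem}[$\circ$]
\item If $\ell(\kappa_1)\ge3$, then $w(\kappa_1)\ge4$.
\item If $\ell(\kappa_1)=2$, then $w(\kappa_1)=2$ and $\kappa_1$ ends in a side sector. Hence $r\ge2$, and $\kappa_2$ begins in a side sector, so $w(\kappa_2)\ge2$.
\end{compactitem}
The same holds at the other end of the run. Thus every run has weight at least $4$. It has weight at least $8$ if $r\ge4$, or if $r=3$ and one of $\kappa_1,\kappa_3$ has angle at least $3$. Three cases remain.

Let $r=3$ and $\ell(\kappa_1)=\ell(\kappa_3)=2$. Then $\kappa_2$ runs from one side sector through the tip sector to the other. So $w(\kappa_2)\ge4$, and the run has weight at least $8$.

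Let $r=2$. Then $\ell(\kappa_1)\equiv\ell(\kappa_2) \pmod 6$, so the run has weight at least $8$ unless both angles are $2$. In that case the run contains exactly one passage on the line that does not bound the tip sector. By Lemma~\ref{lem:link}(1) there is a second run, and the two have total weight at least $8$.

Let $r=1$. Then $\ell(\kappa_1)\in\{7,13,\dots\}$. So $w(\kappa_1)\ge8$, unless $\ell(\kappa_1)=7$ and $\kappa_1$ is not a pleat. In that case $w(\kappa_1)=7$, and one of its narrow neighbors has weight $1$.
\end{proof}

Lemmas~\ref{lem:gb} and~\ref{lem:vertex} give the conclusion of this section.

\begin{prp}\label{prp:deficient}
If $M$ is not aspherical, then some sheet $S$ is a disc with $c(S)\le1$.\qed
\end{prp}

\section{Proof of Main Theorem~\ref{mthm:main}}\label{sec:proof}

We show that a sheet $S$ as in Proposition~\ref{prp:deficient} cannot exist. All its interior vertices are flat, since any other would contribute at least $6$ to $c(S)$. At most one of its corners has positive credit. Every other corner has angle $1$ or $3$, or is a pleat.

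\subsection{The shape of the sheet}

We first remove the pleats. Consider a pleat of $S$ over the tip $p$, whose tip triangle is $pp'p''$. Its first and last faces $T'$, $T''$ are two copies of this triangle. The two boundary edges at the pleat are shared with small sheets, so they end at pinches, where every edge is a fold. Hence $T'$ and $T''$ are each attached to the rest of $S$ along a single edge, one over $pp'$ and the other over $pp''$.

Delete $T'$ and $T''$, and glue one copy of the triangle to both of these edges, which keep their signs. The result is again a flat disc. The pleat has become an interior vertex of angle $6$, adjacent to the boundary. Two corners of angle $1$ have disappeared, and the other corners are unchanged. Different pleats involve different faces $T',T''$, so we can treat them all. Let $P$ be the resulting disc.

Let $q$ be the corner of $P$ with positive credit. If there is none, let $q$ be any corner of angle $1$; one exists by~\eqref{eq:gb}. A vertex of $P$ is \emph{exceptional} if it is a former pleat, or a corner of angle $3$ and credit $0$ whose vertex in $\Sigma$ is not straight. Definition~\ref{def:credit} gives the following properties.

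\begin{compactenum}[(P1)]
\item Every corner other than $q$ has angle $1$ or $3$. If its angle is $1$, it is at a pinch, or it occupies a side sector of a tip. In both cases it is within distance $1$ of a hole that is parallel to neither of its sides.
\item Every exceptional vertex lies over a tip, covers the tip sector, and is on the boundary of $P$ or joined to it by an edge of length $1$.
\item Every non-exceptional interior vertex is flat. Every non-exceptional corner of angle $3$, other than $q$, is half of a straight circuit.
\end{compactenum}

Let $c_1,\dots,c_n$ be the corners of angle $1$ other than $q$, in their order along the boundary from $q$. By~\eqref{eq:gb} we have $\ell(q)=2n-3$, so $n\ge2$. The boundary of $P$ consists of straight \emph{sides}
\[e_0=qc_1,\qquad e_i=c_ic_{i+1}\quad(0<i<n),\qquad e_n=c_nq,\]
which run cyclically through the three families.

A shortest path in a flat disc can bend only at a corner of angle greater than $3$. So every point of $P$ is joined to $q$ by a straight segment, and $P$ is the union of the triangles $qc_ic_{i+1}$. Let $d_i\ge1$ be the distance of $q$ from the line of $e_i$ in this triangle, and put $d_0=d_n=0$.

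\begin{lemma}\label{lem:trap}
For $0<i<n$, the side $e_i$ has length $d_{i-1}+d_i+d_{i+1}$. Moreover, $P$ contains a trapezoid of height $d_i$, possibly a triangle, with base $e_i$, with legs in $e_{i-1}$ and $e_{i+1}$, and with $q$ on its top.
\end{lemma}

\begin{proof}
In $E$, the lines of $e_{i-1},e_i,e_{i+1}$ bound an equilateral triangle that has $e_i$ as a side and contains the image of $q$. The three distances of a point from the sides add up to the side length, which proves the formula. Also $e_0$ has length $d_1$, and $e_n$ has length $d_{n-1}$. Hence $e_{i-1}$ and $e_{i+1}$ have length at least $d_i$. Let $a_-\in e_{i-1}$ and $a_+\in e_{i+1}$ be the points at distance $d_i$ from $c_i$ and $c_{i+1}$, respectively. The triangles $qa_-c_i$, $qc_ic_{i+1}$ and $qc_{i+1}a_+$ form the trapezoid.
\end{proof}

\subsection{Signs along a side}

Fix $i$ and write $d=d_i$. After a symmetry, the trapezoid of Lemma~\ref{lem:trap} is
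\[\{x\ge0,\ y\ge0,\ s-d\le x+y\le s\},\qquad s\ge d.\]
The \emph{ends} of its base are $(0,s)$ and $(s,0)$. Choose $0<J<d$, and let $Q$ be the part of the trapezoid where $x+y\ge s-J$.

\emph{Row $j$} is the segment of $Q$ on the line $x+y=s-j$. For $0<a<s$, the two \emph{columns of index $a$} are the segments of $Q$ on the lines $x=a$ and $y=s-a$. They meet on the base. A row $j$ with $1\le j\le J$ is \emph{clean} if it does not lie on a hole and contains no exceptional vertex. An index is \emph{clean} if the same holds for both of its columns.

By (P3) and Lemma~\ref{lem:link}(3), the sign is constant along a clean row and along each column of a clean index. Let $\gamma(j)$ be the sign of row $j$, and let $\alpha(a)$ be the sign of the column $x=a$. By Lemma~\ref{lem:link}(4), applied on the base, the column $y=s-a$ has sign $-\alpha(a)$.

\begin{lemma}\label{lem:rules}
Let row $j$ be clean. The following rules hold whenever the indices in them are clean.
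\begin{compactenum}[\rm (R1)]
\item $\alpha(j)=\gamma(j)$.
\item $\alpha(s-j)=-\gamma(j)$.
\item If $\alpha(a)=\gamma(j)$, then $\alpha(a+j)=\gamma(j)$. Equivalently, if $\alpha(a+j)=-\gamma(j)$, then $\alpha(a)=-\gamma(j)$.
\end{compactenum}
\end{lemma}

\begin{proof}
Row $j$ meets one leg at $(0,s-j)$, together with a column of sign $-\alpha(j)$. It meets the other leg at $(s-j,0)$, together with a column of sign $\alpha(s-j)$. So Lemma~\ref{lem:link}(4) gives (R1) and (R2). The three signs at the interior vertex $(a,s-a-j)$ are $\alpha(a)$, $-\alpha(a+j)$ and $\gamma(j)$. They are not all equal by Lemma~\ref{lem:link}(3), and this is (R3).
\end{proof}

Thus the two ends send opposite signs toward each other. We show that holes cannot keep them apart. Put
\[L_0=10,\qquad L_{t+1}=20L_t^2,\qquad \Delta=L_3=1.28\cdot10^{17}.\]
Note that $7\Delta<K/4$.

\begin{lemma}\label{lem:height}
We have $d_i\le\Delta$ for all $i$.
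\end{lemma}

\begin{proof}
Suppose that $d=d_i>\Delta$. The proof has three parts.

\medskip\noindent\textbf{Part I. Choice of a scale.}
By (P1), each end of the base is within distance $1$ of a hole. By (S), at most one further hole passes within distance $\Delta$ of it. So there is $t\in\{0,1,2\}$ such that, with $L=L_t$ and $L'=L_{t+1}$,
\begin{equation}\label{eq:gap}
\text{no hole has distance in $[L,L')$ from either end.}
\end{equation}
Put $j=2L$ and $J=j+10$. Then $J^2\le 9L^2<L'/2$, and $s\ge d>L'$.

\medskip\noindent\textbf{Part II. Clean rows and indices.}
Consider an exceptional vertex in $Q$, on row $r$. It is at distance $1$ from two holes of different families. By (P2), either $r\le1$, or the vertex is within distance $1$ of a leg. In the second case, one of the two holes is not parallel to that leg. Its distance from the end of the base on that leg is between $r-1$ and $r+2$. Since $r+2<L'$, condition~\eqref{eq:gap} gives $r\le L$.

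Together with~\eqref{eq:gap}, this shows that the rows $j,j+1,\dots,j+10$ are clean. It also shows that an index $a$ can fail to be clean only in two ways:
\begin{compactitem}[$\circ$]
\item $a\le L+1$ or $s-a\le L+1$; or
\item the point $(a,s-a)$ is within distance $2$ of a hole that is not parallel to the base.
\end{compactitem}
By~\eqref{eq:gap} and (S), respectively, we obtain:
\begin{compactenum}[(a)]
\item If $j\le m\le L'/2$, then the indices $m$ and $s-m$ are clean.
\item Among any $11$ consecutive indices in $[j,s-j]$, at least one is clean. Indeed, at most two holes are involved, and each affects five indices.
\end{compactenum}

\medskip\noindent\textbf{Part III. The contradiction.}
Let $j\le k\le j+10$. By (R1), (R3) and (a), we have $\alpha(m)=\gamma(k)$ for every positive multiple $m\le L'/2$ of $k$. For $k<j+10$ this gives
\[\gamma(k)=\alpha\big(k(k+1)\big)=\gamma(k+1).\]
So the eleven rows have a common sign $\gamma$.

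Every integer $m\in[j^2,j^2+2j]$ is a sum of terms $j$ and $j+1$, and all partial sums lie in $[j,L'/2]$. By (R2), (R3) and (a),
\[\alpha(a)=-\gamma\qquad\text{for all } a\in W:=[s-j^2-2j,\ s-j^2].\]

Now start at the index $a=j$, where $\alpha(a)=\gamma$. As long as $a$ lies to the left of $W$, use (b) to replace it by a clean index in $[a+j,a+j+10]$. By (R3), the sign remains $\gamma$. Since $j+10\le 2j$, we cannot jump over $W$. So we reach an index in $W$ with sign $\gamma$, a contradiction.
\end{proof}

\subsection{Sheets of bounded size}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:plane}}]
Suppose that $M$ is not aspherical, and construct $P$ as above. By Lemmas~\ref{lem:trap} and~\ref{lem:height}, every side of $P$ has length at most $3\Delta$.

If $n\ge3$, the corners $c_1,c_2,c_3$ are formed by three different pairs of families. By (P1), holes of all three families then pass within distance $6\Delta+1$ of $c_1$. This contradicts (S).

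So $n=2$, and $P$ is an equilateral triangle $qc_1c_2$. After a symmetry, the holes that (P1) provides for $c_1$ and $c_2$ are $x=0$ and $y=0$, respectively. Then $c_1c_2$ lies on a line $x+y=s$, the side $c_1q$ is parallel to $y=0$, and the side $c_2q$ is parallel to $x=0$. By (S), no other hole is near $P$, and the only tips near $P$ are $\pm(1,1)$.

Suppose that $c_1$ occupies a side sector of a tip, say of $(1,1)$. Given the directions of its sides, this is the sector between the rays toward $(0,1)$ and $(0,2)$. Then $c_2$ lies on the second ray and has $y\ge2$, although it is within distance $1$ of $y=0$. So $c_1$ is at a pinch, and in the same way so is $c_2$. Hence
\[c_1=(0,s),\qquad c_2=(s,0),\qquad q=(s,s),\]
and we may assume that $s>0$.

If $s=1$, then $P$ is a tip triangle. It has no interior vertex, so no pleat was removed. Thus $S=P$ is small and $c(S)=2$, a contradiction.

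If $s\ge2$, then $P$ contains no tip triangle, so by (P2) it has no exceptional vertex. The holes meet $P$ only in $c_1$ and $c_2$. Therefore, in the coordinates of Lemma~\ref{lem:rules} with $J=1$, row $1$ and all indices are clean. Rules (R1) and (R3) give $\alpha(s-1)=\gamma(1)$, while (R2) gives $\alpha(s-1)=-\gamma(1)$. This last contradiction proves the theorem.
\end{proof}

\section{Proof of Main Theorem~\ref{mthm:random}}

For the negative statements we use the simple triangle test of Falk and Randell~\cite{FR1}, applied in the cover $M$. Here $H\subset(\Z/N)^3$ need not be sparse.

\begin{lemma}\label{lem:simple}
Suppose that $h_1+h_2+h_3=-2$, where $h_i\in H_i$ and $h_i+1\notin H_i$ for all $i$. Then $\HA(H)$ is not aspherical.
\end{lemma}

\begin{proof}
Choose integer representatives with sum $-2$. The lines $x=h_1+1$, $y=h_2+1$, $z=h_3+1$ of $\HB$ bound a unit triangle whose vertices are double points. Let $U$ be a small convex open neighborhood of it. The part of $M$ with real part in $U$ is homotopy equivalent to the complement of these three lines. Its fundamental group is $\Z^3$, generated by the three meridians~\cite{Hat}. These have independent classes in $H_1(\HA(H)^{\comp})$, so $\pi_1(\HA(H)^{\comp})$ contains $\Z^3$. But $\HA(H)^{\comp}$ has the homotopy type of a $2$-complex, so it cannot be aspherical.
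\end{proof}

\begin{proof}[\textbf{Proof of Main Theorem~\ref{mthm:random}}]
For $N\ge K$, the probability that $H$ is not sparse is at most $3KNp^2+2KN^2p^3$. This tends to $0$ if $pN^{2/3}\to0$, and Main Theorem~\ref{mthm:main} applies.

Now let $pN^{2/3}\to\infty$, and put $\rho=p(1-p)\ge p/2$. Let $X$ be the number of triples $(h_1,h_2,h_3)$ as in Lemma~\ref{lem:simple}. Then $\mathbb{E}X=N^2\rho^3$. For fixed $i$ and different $h$, the events ``$h\in H_i$ and $h+1\notin H_i$'' are pairwise independent or disjoint. Two distinct triples with sum $-2$ agree in at most one coordinate. Hence
\[\frac{\operatorname{Var}X}{(\mathbb{E}X)^2}\le\frac{N^2\rho^3+3N^3\rho^5}{N^4\rho^6}=\frac1{N^2\rho^3}+\frac3{N\rho}\longrightarrow0 .\]
By Chebyshev's inequality, $X>0$ with probability tending to $1$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{mcor:gal}}]
The first claim is vacuous if $N<K$, so assume $N\ge K$ for it. The definition of sparsity involves at most $3k^2$ differences and $k^3$ sums, all nonzero. For each of them, say $r$, fewer than $2K$ values of $t$ satisfy $\|tr\|<K$. So $tH$ is sparse for all but at most $8Kk^3$ values of $t$.

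Suppose that the lines with indices $a,b,c$ meet pairwise in double points. Then $\sigma=a+b+c$ is nonzero, and $a-\sigma\in H_1$, $b-\sigma\in H_2$, $c-\sigma\in H_3$. For $t=\sigma^{-1}$, Lemma~\ref{lem:simple} applies to $tH$ with $(h_1,h_2,h_3)=(ta-1,tb-1,tc-1)$.
\end{proof}

\appendix
\section{Appendix: Proof of Lemma~\ref{lem:link}}

A circuit defines a null-homotopic loop in $M_v$. Its winding number around each line vanishes, so the exponents of the passages on each line add up to zero. In particular, no line carries exactly one passage. A circuit has an even number of sectors, since it projects to a closed walk on a cycle of even length.

\medskip\noindent\textbf{Double points.}
Both lines carry at least two passages. Suppose there are four passages in all. Then the two on each line have opposite exponents, and hence the same parity. If no line carries folds, the circuit is flat, and the two crossings on each line have equal signs. If exactly one line carries folds, the circuit is straight. If both do, it stays in one sector, so it is a pinch or has angle $8$.

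A circuit with at least six sectors that is not a pinch visits obtuse sectors at least twice. So its angle is at least $8$.

\medskip\noindent\textbf{Triple points.}
Here $M_v$ is homotopy equivalent to the space of three ordered points in $\CC$, whose cyclic differences are the three defining functions. A circuit with exponents $n_1,n_2,\dots$ gives a relation
\[\sigma_1^{n_1}\sigma_2^{n_2}\sigma_1^{n_3}\cdots=1\]
in the braid group, up to exchanging the generators. We use the representation
\[\sigma_1\mapsto\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad\sigma_2\mapsto\begin{pmatrix}1&0\\-1&1\end{pmatrix}.\]
The images of $\sigma_1^2$ and $\sigma_2^2$ freely generate a free group. So the circuit cannot stay in one sector, which completes (1).

It follows that all three lines carry passages, at least two each. Either there are at least eight sectors, or there are six and each line carries two passages with opposite exponents. Consider the second case. Some line carries crossings. If only one did, then folds and crossings would alternate, which is impossible with four folds and two crossings. So at most one line carries folds, and the circuit is flat or straight. This proves (2).

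As one goes around $v$, consecutive rays are crossed alternately in the increasing and the decreasing direction, because $x+y+z=0$.

In a flat circuit, each line is crossed once in each direction, with opposite exponents. So its two crossings have the same sign. If all three lines had the same sign, the exponents would alternate in sign. The relation, or its inverse, would then be a nonempty product of $\sigma_1$ and $\sigma_2^{-1}$. These matrices are non-negative, with ones on the diagonal and a positive entry off it, so such a product is not the identity. This proves (3).

A straight circuit gives a relation $\sigma_1^k\,W\sigma_2^{-k}W^{-1}=1$, where $k\ne0$, $W=\sigma_2^a\sigma_1^b$, and $a,b$ are the exponents of the crossings in one half. So $W$ maps the fixed line of $\sigma_2$ to that of $\sigma_1$. Since $W$ sends $(0,1)^{T}$ to $(b,1-ab)^{T}$, we get $ab=1$. One of the two crossings is traversed in the increasing and the other in the decreasing direction, so their signs are opposite. This proves (4).\qed

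\end{document}
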